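\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Si}{\Sigma}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{center}
{\Large\bf Tyurin Parameters and the Birational Type\\[0.3cm]
of Hitchin Systems of Non-Coprime Rank and Degree}
\end{center}
\begin{center}
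Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the moduli space of stable bundles of rank $n$ and degree $d$ with
$h=\gcd(n,d)>1$ is not stably birational to the Jacobian, for every smooth complex
projective curve of genus $g\ge h^2+2$. In rank two this covers all curves of genus
at least $6$. In the same range of genera, the phase space of the Hitchin system is
birational to a symmetric power of the cotangent bundle of the curve if and only if
$n$ and $d$ are coprime.
\end{abstract}

\section{Introduction}

Let $\Si$ be a smooth connected complex projective curve of genus $g\ge2$ with
Jacobian $J$. The moduli space $M(n,d)$ of stable bundles of rank $n$ and degree $d$
on $\Si$ is the configuration space of the Hitchin system \cite{Hit}. Any explicit
description of this system, classical or quantum, begins with a choice of
coordinates on $M(n,d)$. A bundle has a determinant, so the best one can hope for is
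to describe a general bundle by a point of $J$ and a number of free parameters. This
is the rationality problem for $M(n,d)$: is it birational to $J\times\bbP^N$?

Tyurin \cite{AT} showed that $M(n,ng)$ is birational to
\begin{equation}
[\Si\times\bbP^{n-1}]^{(ng)}/SL_n(\bbC),
\label{cell}
\end{equation}
where $X^{(k)}$ denotes the $k$-th symmetric power of $X$. The Hitchin system was
written in these parameters by Enriquez and Rubtsov \cite{ER} and by Krichever
\cite{Kr}, and its $r$-matrix was found by Dolgushev \cite{Dol}. Before the division
by $SL_n(\bbC)$, the space (\ref{cell}) is birational to $J\times\bbP^N$. However,
the gauge conditions used in \cite{Kr}, \cite{Dol} single out $n+1$ of the $ng$
points, so the resulting coordinates are multivalued on the moduli space.

A second source of coordinates is separation of variables. Put $\hat g=n^2(g-1)+1$.
When the eigenline bundle on the spectral curve has degree $\hat g$, the phase space
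$T^*M(n,d)$ is birationally symplectomorphic to $(T^*\Si)^{(\hat g)}$ \cite{Hur},
\cite{GNR}, \cite{ER2}. This choice of degree makes $n$ and $d$ coprime. The theorem
in \cite[Section 2.2]{GNR} is formulated for an arbitrary degree and proved for this
one.

After partial results of Newstead \cite{New} and of Boden and Yokogawa \cite{BY},
King and Schofield \cite[Theorem 1.1]{KS} proved that
\begin{equation}
M(n,d)\ \mbox{ is birational to }\ M(h,0)\times\bbP^{(n^2-h^2)(g-1)},
\qquad h=\gcd(n,d).
\label{KS}
\end{equation}
This solves the rationality problem for $h=1$. For $h>1$ it reduces the problem to
the quotient (\ref{cell}) with $n=h$, where the answer is known to be positive if
$g=h=2$ \cite{NR}. There is no universal bundle for $h>1$ \cite{Ram}. The Brauer
class which obstructs it does not by itself obstruct rationality, since the
desingularized moduli spaces with fixed determinant have trivial Brauer group
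\cite{BHH}.

The main statement of this paper (Theorem \ref{main}) is that for $h>1$ the answer is
negative, even stably, on \emph{every} curve of genus $g\ge h^2+2$. Thus in this
range no choice of gauge turns (\ref{cell}) into a single-valued parameterization by
$J\times\bbP^N$. It also follows that the birational separation of variables of
\cite{GNR} does not extend to the non-coprime degrees.

We exhibit two points of $M(n,d)$, over a large field, which have the same
determinant and cannot be joined by a rational curve over that field. This use of
$R$-equivalence is classical \cite{CTS}. The field carries a $p$-adic absolute value,
where $p$ divides $h$. The Tyurin points of our bundle come from eigenvalues of
general elements of a division algebra whose residue algebra is a purely inseparable
field. Algebras of this kind go back to Kato \cite{Kato}, see also \cite{GP}, and
the use of inseparability modulo $p$ in rationality questions over $\bbC$ is due to
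Koll\'ar \cite{Kol}. The new ingredient is Lemma \ref{key}, which shows that such an
algebra cannot degenerate while the determinant of the bundle stays fixed. The curve
is never deformed, and this is why no generality assumption on it is needed.

The paper is arranged as follows. In section 2 we state the theorem, derive it from a
rigidity property of Tyurin divisors, and draw the consequences for the Hitchin
system. The rigidity property is proved in section 3. In section 4 we say what the
theorem leaves open. The appendix contains the proof of a lemma on $p$-adic
coordinates on the Jacobian.

Throughout, two varieties are called stably birational if they become birational
after multiplication by projective spaces. The generic fiber of a rational map is
taken inside its domain of definition. We write $\tr$ and $\Nrd$ for the reduced
trace and the reduced norm of a central simple algebra. The eigenvalues of an element
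are the roots of its reduced characteristic polynomial.

\section{The birational type of the configuration space.}

Fix a prime $p$ dividing $h=\gcd(n,d)$, and let $q$ be the largest power of $p$ which
divides $h$.

\begin{teo}
\label{main}
Let $\Si$ be any smooth connected complex projective curve of genus $g\ge q^2+2$.
Then for every dominant rational map
$$f:J\times\bbP^N\dashrightarrow M(n,d)$$
all closed points of the generic fiber of $f$ have degree divisible by $p$. In
particular, $M(n,d)$ is not stably birational to $J$, and the generic fiber of
$\det:M(n,d)\to\Pic^d(\Si)$ is not retract rational over the function field of
$\Pic^d(\Si)$.
\end{teo}

The last two assertions follow from the first, since the failure of either would
give a map $f$ with a rational section.

We need Tyurin parameters over fields which are not algebraically closed. Let $K$ be
a field containing $\bbC$, and let $R$ be either $K$ or the local ring $K[t]_{(t)}$.
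The stack of stable bundles is a $\mathbb{G}_m$-gerbe over $M(n,d)$. Hence a point
$x\in M(n,d)(R)$ has a class $\psi(x)\in\Br(R)$ and is represented by a
$\psi(x)$-twisted bundle on $\Si_R$. This is the class used in \cite{KS}; for the
language of twisted bundles see \cite{Hof}, \cite{Lie}. We recall three facts.
\begin{itemize}
\item A $\psi$-twisted locally free $R$-module $V_k$ of rank $k$ exists if and only
if the index of $\psi$ divides $k$. Over a field it is unique up to isomorphism.
\item Homomorphisms between $\psi$-twisted objects form an ordinary $R$-module.
\item The index of $\psi(x)$ divides the rank and the Euler characteristic of the
bundle, so it divides $h$.
\end{itemize}
An \emph{\'etale divisor} is a divisor $\G\subset\Si_R$ which is finite and \'etale
over $R$. It \emph{splits} $\psi$ if the image of $\psi$ in $\Br(\G)$ is zero.
\emph{Tyurin parameters of rank $k$ on $\G$} are a section of $\bbP(V_k)$ over $\G$,
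that is, a line in $V_k$ at each point of $\G$.

\begin{lem}
\label{tyu}
Consider maps $\vf:V_k\otimes\cO\to\cE$ of $\psi$-twisted bundles of rank $k$ on
$\Si_R$.
\begin{enumerate}
\item If the divisor $\G$ of $\det\vf$ is \'etale, then it splits $\psi$, and
$\det\cE=\cO(\G)$ as points of the Picard scheme.
\item Let $\G$ be an \'etale divisor which splits $\psi$. The pairs $(\cE,\vf)$ with
divisor $\G$ correspond to Tyurin parameters of rank $k$ on $\G$. For $R=K$ these are
the $K$-points of a $K$-rational variety. For $R=K[t]_{(t)}$ every such pair at $t=0$
extends over $R$.
\item Let $R=K[t]_{(t)}$ and $H^1(\cE|_{t=0})=0$. Then every map $\vf$ given at $t=0$
with an \'etale divisor extends to a map over $R$ with an \'etale divisor.
\end{enumerate}
\end{lem}

\pf The kernel of $\vf|_\G$ is a twisted line bundle on $\G$, and $\det V_k$ comes
from the base. This gives 1. Conversely, a line subbundle of $V_k|_\G$ defines $\cE$
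as the sheaf of sections of $V_k\otimes\cO(\G)$ whose polar part lies in this line.
Since $\G$ is semilocal and splits $\psi$, we have
$\bbP(V_k)_\G\cong\bbP^{k-1}_\G$. The Weil restriction of a projective space is
rational, and its sections lift from the closed fiber of a semilocal scheme. This
gives 2. In 3 the map extends by cohomology and base change. Its divisor is finite
and flat over $R$ with \'etale closed fiber, so it is \'etale. $\Box$

\medskip
Here is the rigidity property behind the theorem. Its proof occupies the next
section.

\begin{pro}
\label{rigid}
Let $g\ge q^2+2$. There exist a field $K\supset\bbC$, a central division algebra $D$
of degree $q$ over $K$, and an \'etale divisor $\G_0\subset\Si_K$ of degree $qg$ with
the following properties.
\begin{enumerate}
\item $\G_0$ splits $D$ and lies over the generic point of $\Si^{(qg)}$.
\item Let $F/K$ be a finite extension of degree prime to $p$, and let
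$R=F[t]_{(t)}$. Let $\psi\in\Br(R)$ have index dividing $q$ and be split by an
\'etale divisor $\G\subset\Si_R$. Suppose that $\psi(0)=[D_F]$, that $\G(0)=\G_0$,
and that $\psi$ is unramified at $t=\infty$. Then $\psi(\infty)\ne0$.
\end{enumerate}
\end{pro}

We first carry this statement over to bundles of rank $n$.

\begin{lem}
\label{points}
Let $g\ge q^2+2$ and let $M^0\subset M(n,d)$ be a dense open set. There are points
$x,x'\in M^0(K)$ with $\det x=\det x'$ such that, for every finite extension $F/K$ of
degree prime to $p$, no rational map $\bbP^1_F\dashrightarrow M(n,d)_F$ is defined at
$0$ and $\infty$ with values $x$ and $x'$.
\end{lem}

\pf Fix $P\in\Si(\bbC)$. After tensoring by a power of $\cO(P)$ we may assume that
$d/n>2g-1$. Write $d=q(g+\nu)$. For $k=q$ and $k=n$, every stable bundle of rank $k$
and degree $d$ is then globally generated and has $H^1=0$. A general set of $k$
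sections degenerates along a reduced divisor. So the irreducible variety $T_k$ of
reduced divisors of degree $d$ with untwisted Tyurin parameters of rank $k$ dominates
$M(k,d)$.

Let $\psi$ be a Brauer class of index dividing $q$ over some field. A \emph{chain}
consists of three successive choices:
\begin{itemize}
\item[(a)] an \'etale divisor $\G$ of degree $qg$ with Tyurin parameters of rank $q$,
such that the resulting bundle $\cE$ is stable and has $H^1(\cE)=0$;
\item[(b)] a map $V_q\otimes\cO\to\cE(\nu P)$ with an \'etale divisor $\G'$;
\item[(c)] Tyurin parameters of rank $n$ on $\G'$, with resulting bundle $\cB$.
\end{itemize}
The untwisted chains over $\bbC$ form a variety $W$. It is built from an open set of
$[\Si\times\bbP^{q-1}]^{(qg)}$ by taking an open set in a vector bundle and then a
bundle of products of projective spaces. By \cite{AT}, a general point of $M(q,qg)$
occurs in (a). Thus $W$ is irreducible and dominates $\Si^{(qg)}$.

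The open set $W^0\subset W$ where $\cB\in M^0$ is nonempty. Indeed, a general point
of $T_q$ gives a bundle $\cE(\nu P)$ with $\cE$ as in (a), a general point of $T_n$
gives a bundle in $M^0$, and over a general divisor $\G'$ both can be arranged. Hence
$W^0$ meets the generic fiber of $W\to\Si^{(qg)}$.

The chains over $K$ with $\psi=[D]$ and $\G=\G_0$ form a twisted form of this generic
fiber. By parts 1 and 2 of Lemma \ref{tyu}, each of the three choices ranges over a
rational variety, so this form has a dense set of $K$-points. Choose a chain over $K$
for which $\cB$ lies in $M^0$, and put $x=[\cB]$. Then $\psi(x)=[D]$.

Over the algebraic closure of $K$ the twisting disappears. So the \emph{untwisted}
Tyurin parameters of rank $n$ on the same divisor $\G'$ which give a bundle in $M^0$
form a nonempty open subset of a $K$-rational variety. A $K$-point of this subset
gives $x'\in M^0(K)$ with $\psi(x')=0$ and $\det x'=\cO(\G')=\det x$.

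Suppose that a rational curve $x(t)$ over $F$ joins $x$ to $x'$. Put $R=F[t]_{(t)}$,
and let $\psi$ be the $p$-primary component of $\psi(x(t))\in\Br(R)$. Its index
divides $q$, we have $\psi(0)=[D_F]$, and $\psi$ is unramified at infinity with
$\psi(\infty)=0$. We extend the chain over $R$ in the reverse order, using Lemma
\ref{tyu}. By part 3, the map $V_n\otimes\cO\to\cB$ extends to the twisted bundle
which represents $x(t)$. Its divisor extends $\G'$ and splits $\psi(x(t))$, hence
also $\psi$. By part 2, the map $V_q\otimes\cO\to\cE(\nu P)$ extends to a map of
$\psi$-twisted bundles with this divisor. In particular $\cE$ extends. By part 3
again, the map $V_q\otimes\cO\to\cE$ extends. Its divisor splits $\psi$ and equals
$\G_0$ at $t=0$. This contradicts Proposition \ref{rigid}. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Write $M=M(n,d)$. The map $\det\circ f$
factors through a surjective morphism $\phi:J\to\Pic^d(\Si)$. Up to translation
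$\phi$ is an isogeny, so it is finite and \'etale. The fibers of $\det$ are
irreducible, so $M'=J\times_{\Pic^d(\Si)}M$ is irreducible, and $f$ lifts to a
rational map $J\times\bbP^N\dashrightarrow M'$ over $J$.

Suppose that the generic fiber of $f$ has a closed point of degree prime to $p$. This
point lies over the generic point of $M'$. Hence both $\deg\phi$ and its degree over
$M'$ are prime to $p$. Spreading it out, we get a dense open set $M^0\subset M$ and a
locally closed subvariety $Y$ of the domain of $f$ which is finite \'etale, of degree
prime to $p$, over the preimage of $M^0$ in $M'$.

Take $x,x'\in M^0(K)$ from Lemma \ref{points}. A finite \'etale scheme of degree
prime to $p$ over a field has a point of degree prime to $p$. We apply this three
times and get an extension $F/K$ of degree prime to $p$ over which $\det x=\phi(j)$
for some $j\in J(F)$, and the points $(j,x)$, $(j,x')$ of $M'$ lift to points
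$(j,w)$, $(j,w')$ of $Y$. The restriction of $f$ to a line in $\{j\}\times\bbP^N$
through these two points joins $x$ to $x'$. This contradicts Lemma \ref{points}.
$\Box$

\medskip
We turn to the phase space.

\begin{cor}
\label{sov}
Under the assumptions of Theorem \ref{main}, the phase space $T^*M(n,d)$ is not
stably birational to $(T^*\Si)^{(\hat g)}$. Consequently, on any curve of genus
$g\ge\gcd(n,d)^2+2$, a birational symplectomorphism
$T^*M(n,d)\dashrightarrow(T^*\Si)^{(\hat g)}$ exists if and only if $\gcd(n,d)=1$.
\end{cor}

\pf The variety $(T^*\Si)^{(\hat g)}$ is birationally symplectomorphic to the
cotangent bundle of $\Si^{(\hat g)}$, and $\Si^{(\hat g)}$ is birational to
$J\times\bbP^{\hat g-g}$. A cotangent bundle is stably birational to its base, so the
first assertion follows from the theorem. If $\gcd(n,d)=1$, then $M(n,d)$ is
birational to $\Si^{(\hat g)}$ by (\ref{KS}), and a birational map lifts to a
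birational symplectomorphism of cotangent bundles. $\Box$

\medskip
The theorem also gives a partial converse to (\ref{KS}).

\begin{cor}
\label{conv}
Put $h'=\gcd(n',d')$. Under the assumptions of Theorem \ref{main}, if $M(n',d')$ is
stably birational to $M(n,d)$, then $p$ divides $h'$. In particular, let $h$ and $h'$
be squarefree, and let $g\ge p^2+2$ for every prime $p$ dividing $hh'$. Then $M(n,d)$
and $M(n',d')$ are stably birational if and only if $h=h'$.
\end{cor}

\pf We may assume that $d'$ is large. The variety $T$ of untwisted Tyurin parameters
of rank $n'$ and degree $d'$ is birational to $J\times\bbP^N$. The generic point of
$M(n',d')$ becomes an ordinary bundle over an extension of degree dividing $h'$, and
there it lifts to $T$. If $p\nmid h'$, the map $T\dashrightarrow M(n',d')$ therefore
has an \'etale multisection of degree prime to $p$ over a dense open set. Given a
birational map $M(n',d')\times\bbP^{k'}\dashrightarrow M(n,d)\times\bbP^k$, pull this
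multisection back to $M(n,d)\times\{c\}$ for a general $c\in\bbP^k$. This gives a
point of degree prime to $p$ on the generic fiber of
$T\times\bbP^{k'}\dashrightarrow M(n,d)$, contrary to the theorem. The last assertion
follows by symmetry and from (\ref{KS}). $\Box$

\medskip
\noindent{\bf Example.} For $n=2$ and even $d$ we have $q=2$. So $M(2,0)$ is not
stably birational to $J$ on any curve of genus at least $6$, for instance on the
Fermat quintic or on the curve $y^2=x^{13}+1$. Some restriction on the genus is
necessary. For $g=2$ the moduli space of semistable bundles of rank $2$ and degree
$0$ is a $\bbP^3$-bundle over $J$ \cite{NR}. It has the section
$L\mapsto\cO\oplus L$, and so it is birational to $J\times\bbP^3$.

\section{The proof of the rigidity property.}

We construct $D$ so that its reduced trace is as small, $p$-adically, as the equality
$\tr 1=q$ allows. We then prove a gap statement. If a nearby algebra is split by a
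divisor linearly equivalent to $\G_0$, then its trace is just as small. Proposition
\ref{rigid} follows by a connectedness argument along a path from $t=0$ to
$t=\infty$.

We fix on $\bbC$ a complete non-archimedean absolute value which extends the $p$-adic
one and takes all positive real values. To obtain one, adjoin to $\mathbb{Q}$ a
variable of absolute value $r$ for every $r>0$, take the Gauss norm, and pass to the
completion of the algebraic closure. The result is algebraically closed and has the
cardinality of the continuum, so it is isomorphic to $\bbC$.

For a valued field or division algebra $F$ we write $O_F$ for the valuation ring and
$\bar F$ for the residue ring. Vectors carry the maximum norm, and
$\D=\{|z|<1\}$. Geometric points are taken in complete algebraically closed
extensions of $\bbC$.

\subsection{The division algebra and the divisor.}

The following lemma is all we need to know about the curve. It is proved in the
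appendix.

\begin{lem}
\label{discs}
There are disjoint analytic open discs $\D_1,\dots,\D_g$ in $\Si$, points
$P_i\in\D_i(\bbC)$, rational functions $z_i$ with $z_i(P_i)=0$ which identify $\D_i$
with $\D$, and a commutative $g$-dimensional formal group law $\oplus$ over $O_\bbC$,
with the following properties.
\begin{enumerate}
\item The Abel map $(Q_1,\dots,Q_g)\mapsto\sum_i(Q_i-P_i)$ is an injective
homomorphism $(\D^g,\oplus)\to J$ on geometric points.
\item The logarithm of $\oplus$, which is a homomorphism from $\D^g$ to the additive
group of $g$-vectors, has the form $\la(z)=\sum_i\la_i(z_i)$. Here
\begin{equation}
\la_i'(z)\in{\bf e}_i+z\,O_\bbC[[z]]^g,
\label{log}
\end{equation}
where ${\bf e}_1,\dots,{\bf e}_g$ is the standard basis.
\item Let $[q]$ be multiplication by $q$ for $\oplus$. For every $\ve<1$ there is
$\theta<1$ such that $z\in\D^g$ and $|[q]z|\le\ve$ imply $|z|\le\theta$.
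\end{enumerate}
\end{lem}

Put
$$\eta=|q|\,|p|^{-1/2},\qquad \ve=|p|^{1/(2q)},$$
and note that $\eta>|q|$. Take $\theta$ from part 3 of the lemma and choose
$\rho\in\bbC$ with $\theta<|\rho|<1$.

Let $I=(j,k)$ run over the $q^2$ pairs with $0\le j,k<q$. Let $K$ be the completion
of the field of rational functions over $\bbC$ in the variables
$$a,\quad b,\quad y_{iI}\qquad(1\le i\le g)$$
for the Gauss norm in which all variables have absolute value $1$. The partial
derivatives with respect to these variables satisfy
\begin{equation}
|\pa c|\le|c|\quad\mbox{for all }c.
\label{der}
\end{equation}
We call a complete valued extension $F$ of $K$ \emph{admissible} if they all extend
to derivations of $F$ which satisfy (\ref{der}). There are two examples to note.
\begin{itemize}
\item A finite extension $F/K$ of degree prime to $p$ is admissible. The value group
cannot grow, and the defect is a power of $p$ by Ostrowski's theorem. So
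$[\bar F:\bar K]=[F:K]$, the residue extension is separable, and $O_F$ is \'etale
over $O_K$. The extended derivations therefore preserve $O_F$. This implies
(\ref{der}), since they kill $\bbC$ and $|F|=|\bbC|$.
\item If $F$ is admissible and $r>0$, let $F_r$ be the completion of $F(t)$ for the
norm $|\sum c_kt^k|_r=\max|c_k|r^k$. It is admissible: put $\pa t=0$.
\end{itemize}
For an admissible $F$ the derivations descend to $\bar F$. Hence $\bar a,\bar b$ are
$p$-independent in $\bar F$, and
$$l_F=\bar F[\bar a^{1/q},\bar b^{1/q}]$$
is a field of degree $q^2$ over $\bar F$.

Let $\zeta$ be a primitive $q$-th root of unity, and let $D$ be the symbol algebra
over $K$ with generators $u,v$ and relations
$$u^q=a,\qquad v^q=b,\qquad vu=\zeta uv.$$
It has the basis $w_I=u^jv^k$. Since $|\zeta-1|<1$, the structure constants of this
basis reduce to those of $l_F$.

Let $A$ be a central simple algebra of degree $q$ over an admissible field $F$. We
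call a basis $W_I$ of $A$ \emph{standard} if its structure constants differ from
those of $w_I$ by elements of absolute value less than $1$. Since $l_F$ is a field,
the maximum norm in a standard basis is multiplicative. So $A$ is then a division
algebra, and this norm is the unique extension
\begin{equation}
|Z|=|\Nrd Z|^{1/q}
\label{norm}
\end{equation}
of the absolute value of $F$ (see \cite{TW}). This applies to $D_F$. As $\tr1=q$ and
$\tr w_I=0$ for $I\ne(0,0)$, we have
\begin{equation}
|\tr Z|\le|q|\,|\Nrd Z|^{1/q}
\label{strong}
\end{equation}
for all $Z\in D_F$.

Now put
$$Y_i=\sum_Iy_{iI}w_I,\qquad X_i=\rho Y_i\qquad(1\le i\le g).$$
Let $\G_0$ be the divisor which consists, for each $i$, of the points of $\D_i$ whose
coordinates $z_i$ are the eigenvalues of $X_i$. Over the algebraic closure of
$\bbC(a,b)$ the $Y_i$ are independent generic matrices. So the $qg$ eigenvalues are
algebraically independent over $\bbC$, and $\G_0$ is \'etale and lies over the
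generic point of $\Si^{(qg)}$. Its residue fields $K[X_i]$ are maximal subfields of
$D$, so it splits $D$. This proves part 1 of Proposition \ref{rigid}.

\subsection{Derivatives of the determinant.}

\begin{lem}
\label{key}
Let $g\ge q^2+2$, let $F$ be admissible, and let $A$ be a central simple $F$-algebra
of degree $q$. Let $\G\subset\Si_F$ be an \'etale divisor which splits $A$ and is
linearly equivalent to $\G_0$. Assume that $\G$ has $q$ geometric points in each
$\D_i$, and that
\begin{equation}
|\tr Z|\le\eta\,|\Nrd Z|^{1/q}\quad\mbox{for all }Z\in A.
\label{weak}
\end{equation}
Then the points of $\G$ in $\D_i$ have $|z_i|=|\rho|$, the algebra $A$ has a standard
basis, and the stronger inequality (\ref{strong}) holds on $A$.
\end{lem}

\pf \emph{Step 1: the residue algebra is a field.} An idempotent other than $0$ and
$1$ has zero reduced norm and nonzero reduced trace. So (\ref{weak}) implies that $A$
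is a division algebra, with absolute value (\ref{norm}). All eigenvalues of $Z\in A$
have absolute value $|Z|$.

Let $Z\in O_A$, and let $e_k$ be the elementary symmetric functions of its
eigenvalues. Newton's identities
$$ke_k=\sum_{m=1}^k(-1)^{m-1}e_{k-m}\tr Z^m$$
give $|ke_k|\le\eta$. For $0<k<q$ we have $|k|\ge|q/p|$, and so
$|e_k|\le|p|^{1/2}$. Therefore every eigenvalue $\xi$ satisfies
$|\xi^q-\Nrd Z|\le|p|^{1/2}$. Since $(\xi-\tilde\xi)^q\equiv\xi^q-\tilde\xi^q$ modulo
$p$, we get
\begin{equation}
|\xi-\tilde\xi|\le\ve\quad\mbox{for any two eigenvalues $\xi,\tilde\xi$ of }Z\in O_A.
\label{close}
\end{equation}

Let $\sigma(Z)$ be the common residue of the eigenvalues, in an algebraic closure of
$\bar F$. It is the unique $q$-th root of the residue of $\Nrd Z$, so $\sigma$ is
multiplicative. Clearly $\sigma(1+Z)=1+\sigma(Z)$. Writing $Z+Z'=Z(1+Z^{-1}Z')$ for
$|Z'|\le|Z|$, $Z\neq 0$, we see that $\sigma$ is additive. Thus $\sigma$ identifies
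$\bar A$ with a field extension of $\bar F$, of degree at most $q^2$. The same
construction for $D_F$ gives the field $l_F$.

\smallskip
\emph{Step 2: the divisor is close to $\G_0$.} The part of $\G$ in $\D_i$ is an
\'etale $F$-scheme of degree $q$ which splits the division algebra $A$. Its
coordinate ring is therefore a field, and it embeds in $A$. Let $X_i'\in A$ be the
image of $z_i$. The eigenvalues of $X_i'$ are the coordinates of the points of $\G$
in $\D_i$.

Choose an eigenvalue $\xi_i$ of each $X_i$ and an eigenvalue $\xi_i'$ of each $X_i'$.
They form vectors $\xi,\xi'\in\D^g$. By part 1 of Lemma \ref{discs}, the common class
of $\G_0-q\sum P_i$ and $\G-q\sum P_i$ is represented by a unique point $L\in\D^g$.
It is the $\oplus$-sum of the vectors $\tilde\xi\,{\bf e}_i$, over all $i$ and all
eigenvalues $\tilde\xi$ of $X_i$. The same holds with $X_i'$ in place of $X_i$. The
group law has integral coefficients, so (\ref{close}) gives
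$$|L-[q]\xi|\le\ve,\qquad|L-[q]\xi'|\le\ve.$$
Hence $|[q](\xi'\ominus\xi)|\le\ve$, and by the choice of $\theta$
$$|\xi'-\xi|\le|\xi'\ominus\xi|\le\theta<|\rho|.$$
It follows that $|X_i'|=|\rho|$ and $\sigma(X_i'/\rho)=\sigma(Y_i)$.

Since $g\ge q^2$, the matrix $(\bar y_{iI})$ has rank $q^2$, and the elements
$\sigma(Y_i)$ span $l_F$ over $\bar F$. Comparing degrees, we get $\bar A=l_F$.
Choose $U,V\in O_A$ with $\sigma(U)=\sigma(u)$ and $\sigma(V)=\sigma(v)$. Then
$W_I=U^jV^k$ is a standard basis of $A$, and
\begin{equation}
X_i'=\rho\sum_Iy'_{iI}W_I,\qquad|y'_{iI}-y_{iI}|<1.
\label{coord}
\end{equation}

\smallskip
\emph{Step 3: a derivation of both algebras.} Put $\delta=\max_I|\tr W_I|$, and fix
an index $I_0$ where the maximum is attained. Then $|\tr Z|\le\delta|Z|$ on $A$, and
it remains to show that $\delta\le|q|$.

Consider the variety of pairs of complex $q\times q$ matrices $U,V$ for which the
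monomials $U^jV^k$ form a basis of the matrix algebra. It has dimension $2q^2$, and
$PGL_q$ acts on it freely by conjugation. The structure constants of the basis are
invariant functions on it. Hence the structure constants of our basis $W_I$ generate
a subfield of $F$ of transcendence degree at most
$$2q^2-(q^2-1)=q^2+1$$
over $\bbC$. A $\bbC$-linear derivation kills this subfield as soon as it kills a
transcendence basis. Since $g>q^2+1$, there is a derivation
$$\pa=\sum_{i=1}^gc_i\frac{\pa}{\pa y_{iI_0}},\qquad c_i\in F,\quad\max_i|c_i|=1,$$
which kills all the structure constants of $W_I$. It also kills $a$ and $b$, and it
satisfies (\ref{der}).

Let $\pa$ act on the coordinates in the bases $W_I$ and $w_I$. In this way it extends
to derivations of both $A$ and $D_F$. These extensions commute with $\tr$ and satisfy
$|\pa Z|\le|Z|$.

\smallskip
\emph{Step 4: two computations of $\pa\la(L)$.} By part 2 of Lemma \ref{discs},
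$$\sum_i\tr\la_i(X_i)=\la(L)=\sum_i\tr\la_i(X_i').$$
We apply $\pa$. Since $\pa\tr X^m=m\tr(X^{m-1}\pa X)$, we obtain an equality in
$F^g$:
\begin{equation}
\sum_i\tr\big(\la_i'(X_i)\,\pa X_i\big)=\sum_i\tr\big(\la_i'(X_i')\,\pa X_i'\big).
\label{both}
\end{equation}
By (\ref{log}) and (\ref{strong}), the left side has norm at most $|q||\rho|$.

Choose $i$ with $|c_i|=1$. By (\ref{log}), the $i$-th component of the right side
differs from $\tr\pa X_i'$ by at most $\delta|\rho|^2$. By (\ref{coord}),
$$\tr\pa X_i'=\rho\,c_i\tr W_{I_0}+\rho\sum_I\pa(y'_{iI}-y_{iI})\tr W_I.$$
The first term has absolute value $\delta|\rho|$, and the second is strictly smaller
by (\ref{der}). So the $i$-th component of the right side of (\ref{both}) has
absolute value exactly $\delta|\rho|$. Hence $\delta\le|q|$, and the lemma is proved.
$\Box$

\subsection{The path from zero to infinity.}

We now prove part 2 of Proposition \ref{rigid}. The field $F$ is admissible. The
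class of $\G$ defines a rational map $\bbP^1_F\dashrightarrow\Pic^{qg}(\Si)_F$, which
must be constant. So $\G$ is linearly equivalent to $\G_0$. Let $A$ be the central
simple $F(t)$-algebra of degree $q$ in the class $\psi$. Since $\psi$ is unramified
at $0$ and $\infty$, the algebra $A$ has Azumaya orders over the local rings of these
two points. The fiber of the order at $0$ is $D_F$.

For $r>0$ let $A_r$ and $\G_r$ be obtained from $A$ and $\G$ by extending scalars to
the admissible field $F_r$. For $r=0$ take the fibers $D_F$ and $\G_0$ at $t=0$. For
$c\in F(t)$ the function $r\mapsto|c|_r$ is continuous. It tends to $|c(0)|$ as
$r\to0$ if $c$ is regular at $0$, and to $|c(\infty)|$ as $r\to\infty$ if $c$ is
regular at $\infty$.

In the same way, $r\mapsto\G_r$ is a continuous map from $[0,\infty)$ to the
Berkovich space \cite{Ber} of $\Si_F^{(qg)}$. In this space the divisors with $q$
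points in each $\D_i$ form an open subset, an open polydisc. Those whose points in
addition satisfy $|z_i|\le|\rho|$ form a compact polydisc inside it.

Call $r\in[0,\infty)$ \emph{good} if $\G_r$ lies in the compact polydisc and
(\ref{strong}) holds on $A_r$. The value $r=0$ is good.

\emph{The good values form a closed set.} For the condition on $\G_r$ this is clear.
For $r>0$ it is enough to check (\ref{strong}) on the dense subset $A\subset A_r$,
and for a fixed $Z\in A$ both sides are continuous in $r$.

\emph{The good values form an open set.} Let $r_0$ be good. There is a basis $W_I$ of
$A$ over $F(t)$ which is standard in $A_{r_0}$. For $r_0>0$ we get it by
approximating the basis given by Lemma \ref{key}. For $r_0=0$ we lift the $w_I$ to
the Azumaya order. At $r_0$ we have $|\tr W_I|\le|q|<\eta$. The conditions that $W_I$
be standard and that $|\tr W_I|<\eta$ are finitely many strict inequalities on
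absolute values of elements of $F(t)$. So they hold for all $r$ near $r_0$. For such
$r$ the norm (\ref{norm}) on $A_r$ is the maximum norm in the basis $W_I$, and hence
(\ref{weak}) holds on $A_r$. For $r$ near $r_0$ the divisor $\G_r$ also stays in the
open polydisc. By Lemma \ref{key}, all these $r$ are good.

Since $[0,\infty)$ is connected, every $r$ is good. Suppose that $\psi(\infty)=0$.
Then the fiber of the Azumaya order at infinity is the algebra of $q\times q$
matrices over $F$. Lift an idempotent of rank one to an element $Z$ of this order. As
$r\to\infty$ we have $|\tr Z|_r\to1$ and $|\Nrd Z|_r\to0$, which contradicts
(\ref{strong}). This proves Proposition \ref{rigid}, and with it Theorem \ref{main}.
$\Box$

\section{Concluding remarks.}

The theorem concerns bundles with varying determinant, which form the configuration
space of the $GL_n$ Hitchin system. It does not decide whether the moduli space
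$M(n,L)$ with a fixed determinant $L$ is rational over $\bbC$. Our proof
differentiates the determinant, and a determinant defined over $\bbC$ has no nonzero
derivatives. The theorem does give an equivariant statement. We have
$M(n,d)=(M(n,L)\times J)/J[n]$, and $J[n]$ acts freely on $J$. So under the
assumptions of the theorem, $M(n,L)$ is not $J[n]$-equivariantly birational to a
linear representation, since otherwise $M(n,d)$ would be birational to a vector
bundle over $J/J[n]\cong J$.

The full strength of the inequality $g\ge q^2+2$ is used only in Step 3 of Lemma
\ref{key}, where the $g$ coordinates of the determinant must outnumber the $q^2+1$
invariants of a pair of matrices. We do not claim that the bound is sharp. In rank
two the theorem says nothing about $g=3,4,5$. Likewise, Corollary \ref{conv} recovers
the primes dividing $h$, but not their exponents.

Finally, the theorem bears on the explicit formulas of \cite{Kr}, \cite{Dol}. The Lax
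matrix and the $r$-matrix are simple on the extended phase space, before the
reduction by $SL_n(\bbC)$. By Corollary \ref{sov}, for $g\ge n^2+2$ the reduced phase
space in degree $ng$ has no single-valued separated coordinates. Nor can it be
parameterized birationally by a point of $J$ and free parameters. Coordinates of
either kind require a framing or a finite cover.

\section*{Appendix. The proof of Lemma \ref{discs}.}

Put $O=O_\bbC$. Since $\bbC$ is algebraically closed, $\Si$ has a stable model
$\mathcal{X}$ over $O$ \cite{DM}. Its special fiber $X$ is a reduced connected nodal
curve of arithmetic genus $g$. The group scheme $G=\Pic^0_{\mathcal{X}/O}$ is smooth
and separated, its generic fiber is $J$, and its special fiber is a semi-abelian
variety \cite[9.4, Theorem 1]{BLR}.

The space $H^0(X,\omega_X)$ has dimension $g$, and a nonzero section cannot vanish at
all smooth points. So we can choose distinct smooth points
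$\bar P_1,\dots,\bar P_g$ for which the evaluation map
$$H^0(X,\omega_X)\to\bigoplus_i\omega_X|_{\bar P_i}$$
is bijective. Lift them to sections $P_i$ of $\mathcal{X}$, and let $z_i$ be a local
equation of $P_i$ at $\bar P_i$. The points of $\Si$ which reduce to $\bar P_i$ form
an open disc $\D_i$ with coordinate $z_i$.

The Abel map is a morphism to $G$ from a neighborhood of the section
$(P_1,\dots,P_g)$ in $\mathcal{X}^g$. Its differential at
$(\bar P_1,\dots,\bar P_g)$ is dual to the evaluation map, so it is \'etale there.
Hence the $z_i$ are coordinates on the formal group of $G$, and we let $\oplus$ be
the group law in these coordinates. By Hensel's lemma, for a complete algebraically
closed extension $\Omega$ of $\bbC$ the Abel map identifies $\D^g(\Omega)$ with the
kernel of $G(O_\Omega)\to G(\bar\Omega)$. This kernel is a subgroup of $J(\Omega)$,
which proves 1.

By construction $(z_1,\dots,z_g)=z_1{\bf e}_1\oplus\dots\oplus z_g{\bf e}_g$. So
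$\la(z)=\sum\la_i(z_i)$ with $\la_i(z)=\la(z{\bf e}_i)$. The logarithm is tangent to
the identity, and the differentials of its components are invariant forms with
coefficients in $O[[z_1,\dots,z_g]]$. This gives (\ref{log}) and the convergence of
$\la$ on $\D^g$, and proves 2.

Multiplication by $q$ on a semi-abelian variety has finite kernel. So, modulo the
maximal ideal of $O$, the ideal generated by the components $[q]_1,\dots,[q]_g$
contains $z_1^m,\dots,z_g^m$ for some $m$. Lifting these relations, we get
$$z_i^m=\sum_jh_{ij}(z)\,[q]_j(z)+s_i(z),\qquad h_{ij},s_i\in O[[z_1,\dots,z_g]],$$
where all coefficients of $s_i$ have absolute value less than $1$. Let $\kappa<1$
bound the finitely many coefficients of the $s_i$ in degrees at most $m$. Let
$z\in\D^g$ be nonzero with $|[q]z|\le\ve$. Choosing $i$ with $|z_i|=|z|$, we find
$$|z|^m\le\max(\ve,\kappa,|z|^{m+1}).$$
Since $|z|^{m+1}<|z|^m$, part 3 holds with $\theta=\max(\ve,\kappa)^{1/m}$. $\Box$

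\begin{thebibliography}{99}

\bibitem{Ber} V. Berkovich, Spectral Theory and Analytic Geometry over
Non-Archimedean Fields, AMS, 1990.

\bibitem{BHH} I. Biswas, A. Hogadi and Y. Holla, The Brauer group of
desingularization of moduli spaces of vector bundles over a curve, Cent. Eur. J.
Math. {\bf 10} (2012).

\bibitem{BY} H. Boden and K. Yokogawa, Rationality of moduli spaces of parabolic
bundles, alg-geom/9610013.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, N\'eron Models, Springer,
1990.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, La $R$-\'equivalence sur
les tores, Ann. Sci. \'Ecole Norm. Sup. {\bf 10} (1977), 175--229.

\bibitem{DM} P. Deligne and D. Mumford, The irreducibility of the space of curves of
given genus, Publ. Math. IHES {\bf 36} (1969), 75--109.

\bibitem{Dol} V.A. Dolgushev, $R$-matrix structure of Hitchin system in Tyurin
parameterization, math.AG/0209145.

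\bibitem{ER} B. Enriquez and V. Rubtsov, Hecke--Tyurin parametrization of the Hitchin
and KZB systems, math/9911087.

\bibitem{ER2} B. Enriquez and V. Rubtsov, Quantizations of Hitchin and
Beauville--Mukai integrable systems, math/0209294.

\bibitem{GP} S. Garibaldi and H. Petersson, Wild Pfister forms over Henselian fields,
$K$-theory, and conic division algebras, arXiv:1002.3280.

\bibitem{GNR} A. Gorsky, N. Nekrasov and V. Rubtsov, Hilbert schemes, separated
variables, and D-branes, hep-th/9901089.

\bibitem{Hit} N. Hitchin, Stable bundles and integrable systems, Duke Math. J.
{\bf 54} (1987), 91--114.

\bibitem{Hof} N. Hoffmann, Moduli stacks of vector bundles on curves and the
King--Schofield rationality proof, math/0511660.

\bibitem{Hur} J. Hurtubise, Integrable systems and algebraic surfaces, Duke Math. J.
{\bf 83} (1996), 19--50.

\bibitem{Kato} K. Kato, A generalization of local class field theory by using
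$K$-groups I, J. Fac. Sci. Univ. Tokyo Sect. IA {\bf 26} (1979), 303--376.

\bibitem{KS} A. King and A. Schofield, Rationality of moduli of vector bundles on
curves, Indag. Math. {\bf 10} (1999), 519--535; math/9907068.

\bibitem{Kol} J. Koll\'ar, Nonrational hypersurfaces, J. Amer. Math. Soc. {\bf 8}
(1995), 241--249.

\bibitem{Kr} I. Krichever, Vector bundles and Lax equations on algebraic curves,
hep-th/0108110.

\bibitem{Lie} M. Lieblich, Twisted sheaves and the period-index problem, Compos.
Math. {\bf 144} (2008), 1--31.

\bibitem{NR} M.S. Narasimhan and S. Ramanan, Moduli of vector bundles on a compact
Riemann surface, Ann. of Math. {\bf 89} (1969), 14--51.

\bibitem{New} P.E. Newstead, Rationality of moduli spaces of stable bundles, Math.
Ann. {\bf 215} (1975), 251--268; correction, {\bf 249} (1980), 281--282.

\bibitem{Ram} S. Ramanan, The moduli spaces of vector bundles over an algebraic
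curve, Math. Ann. {\bf 200} (1973), 69--84.

\bibitem{TW} J.-P. Tignol and A. Wadsworth, Value Functions on Simple Algebras, and
Associated Graded Rings, Springer, 2015.

\bibitem{AT} A. Tyurin, Classification of vector bundles over an algebraic curve of
arbitrary genus, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 29} (1965), 657--688.

\end{thebibliography}

\end{document}
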